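\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{subsection}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\inv}{inv}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\BS}{\mathrm{BS}}
\newcommand{\rel}{\mathrm{rel}}
\newcommand{\topp}{\mathrm{top}}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
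\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\kk}{\mathfrak k}

\title{Invariant cohomology of affine Deligne--Lusztig varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The Chen--Zhu conjecture, proved by Zhou--Zhu and by Nie, counts the top-dimensional components of an affine Deligne--Lusztig variety modulo $J_b(F)$ by a weight multiplicity of the dual group. We extend this count from the top degree to all cohomological degrees. For basic $b$, the $J_b(F)$-invariant cohomology of $X_{\le\mu}(b)$ with coefficients in the Satake sheaf is canonically the quotient of $V_\mu$ by the weight spaces of weights $\lambda\not\le\lambda_b$. For general $b$ we prove a corresponding formula for the slope-filtered variety. The main tools are the partial Frobenius, traces of correspondences, and foldings of the apartment.
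\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{The main result}
Affine Deligne--Lusztig varieties were defined by Rapoport \cite{Rap} as group-theoretic models for isogeny classes in the special fibers of Shimura varieties. Through $p$-adic uniformization, their cycles and cohomology govern those of basic loci. Their irreducible components are now well understood. This paper is about their cohomology below the top degree.

Let $F$ be a non-archimedean local field of any characteristic, with residue field $\mathbb F_q$. Write $L$ for its completed maximal unramified extension and $\sigma$ for the Frobenius. Let $G$ be a connected reductive group over $\mathcal O_F$, with a Borel pair $T\subset B$ and half sum of positive roots $\rho$. Put $K=G(\mathcal O_L)$ and $\Gr=G(L)/K$, and let $t^\lambda$ be the value of $\lambda\in X_*(T)$ at a uniformizer. For $b\in G(L)$ and dominant $\mu$, put
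\[
X_\mu(b)=\{gK\mid g^{-1}b\sigma(g)\in Kt^\mu K\},\qquad X_{\le\mu}(b)=\bigcup_{\mu'\le\mu}X_{\mu'}(b).
\]
We assume that these are non-empty, that is, $[b]\in B(G,\mu)$. The $\sigma$-centralizer $J=J_b(F)$ acts on them, and on the set $\Sigma^{\topp}$ of top-dimensional irreducible components of $X_\mu(b)$.

Let $V_\mu$ be the irreducible representation of the dual group $\widehat G$ of highest weight $\mu$. For $\lambda$ in the group of coinvariants $X_*(T)_\sigma$, let $V_\mu(\lambda)_{\rel}$ be the sum of the weight spaces whose weights map to $\lambda$. We order $X_*(T)_\sigma$ by the images of the positive coroots. Let $\lambda_b\in X_*(T)_\sigma$ be the best integral approximation from below of the dominant Newton point $\nu_b$ (see \S\ref{ss:basic}). The numerical form of the Chen--Zhu conjecture, a theorem of Zhou--Zhu \cite{ZZ} and Nie \cite{Nie}, is
\begin{equation}\label{eq:CZ}
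|J\backslash\Sigma^{\topp}|=\dim V_\mu(\lambda_b)_{\rel}.
\end{equation}

Let $\cF_\mu$ be the pull-back to $X_{\le\mu}(b)$, under $g\mapsto g^{-1}b\sigma(g)$, of the intersection complex $\IC_\mu$ of the Schubert variety $\Gr_{\le\mu}$. The left side of \eqref{eq:CZ} is the dimension of the top-degree part of $H^*(X_{\le\mu}(b),\cF_\mu)^J$. Geometric Satake identifies $V_\mu$ with $H^*(\Gr,\IC_\mu)$, and pull-back of classes gives a graded map (see \S\ref{ss:taut})
\[
\res:V_\mu\longrightarrow H^*(X_{\le\mu}(b),\cF_\mu)^J .
\]

\begin{thmA}[Theorem \ref{thm:basic}]
Let $b$ be basic. Then $\res$ is surjective, and its kernel is $\bigoplus_{\lambda\not\le\lambda_b}V_\mu(\lambda)_{\rel}$. Thus for every $i$ there is a canonical isomorphism
\[
H^i(X_{\le\mu}(b),\cF_\mu)^J\cong\bigoplus_{\lambda\le\lambda_b,\ \langle\lambda,2\rho\rangle=i}V_\mu(\lambda)_{\rel}.
\]
\end{thmA}

The case $i=\langle\lambda_b,2\rho\rangle$ gives \eqref{eq:CZ}. For minuscule $\mu$ the complex $\cF_\mu$ is a shifted constant sheaf, and $\res$ is a ring homomorphism out of the cohomology of the partial flag variety $\Gr_\mu$. Theorem A then presents the ring $H^*(X_\mu(b),\Ql)^J$ as the quotient of $H^*(\Gr_\mu,\Ql)$ by an explicit set of Schubert classes. For instance, in the supersingular Siegel case of genus $g$ it is a quotient of dimension $\binom{g}{\lfloor g/2\rfloor}$ of the cohomology ring of the Lagrangian Grassmannian.

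For general $b$, let $Q=MN$ be the standard parabolic subgroup whose Levi factor $M$ is the centralizer of $\nu_b$. We may assume that $b$ is a basic element of $M(L)$ with Newton point $\nu_b$. There are maps $\iota:\Gr_Q\to\Gr$ and $\pi:\Gr_Q\to\Gr_M$, and $\iota$ is a decomposition of $\Gr$ into locally closed pieces. The variety $\iota^{-1}X_{\le\mu}(b)$ classifies lattices together with their slope filtrations. Let $\le_M$ be the order defined by the positive coroots of $M$.

\begin{thmB}[Theorem \ref{thm:general}]
For every $b$ and every $i$,
\[
H^i(\Gr_M,\pi_!\iota^*\cF_\mu)^J\cong\bigoplus_{\lambda\le_M\lambda_b,\ \langle\lambda-2\nu_b,2\rho\rangle=i}V_\mu(\lambda)_{\rel}.
\]
In the top degree this gives \eqref{eq:CZ} for all $(G,\mu,b)$.
\end{thmB}

\subsection{Previous results}
Cases of the Chen--Zhu conjecture were proved by Xiao--Zhu \cite{XZ} and Hamacher--Viehmann \cite{HV} before \cite{ZZ,Nie}. Since then, He--Zhou--Zhu \cite{HZZ} and Nie \cite{Nie} have shown that the stabilizers of the components are parahoric subgroups of maximal volume. Sadhukhan \cite{Sad} has extended \eqref{eq:CZ} to the affine flag variety of a split group, under regularity hypotheses. These results all concern the top dimension.

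In lower dimensions the closest results we know are the following.
\begin{itemize}
\item For $\mathrm{GL}_n$, minuscule $\mu$ and superbasic $b$, Viehmann \cite{Vie} paved $X_\mu(b)$ by affine spaces. This gives the Betti numbers in that case.
\item Kret \cite{Kret} counted points on the basic strata of some unitary Shimura varieties. Dyck paths, which index our weights in that case, occur in his formulas.
\item For minuscule $\mu$ and basic $b$, Shimada \cite{Shi} studied the Chen--Viehmann strata of $X_\mu(b)$ that have parahoric stabilizer. By explicit counting he found that the number of their $J$-orbits is $\sum_{\lambda\le\lambda_b}\dim V_\mu(\lambda)_{\rel}$. Theorem A shows that this number is the total dimension of the invariant cohomology.
\end{itemize}
An analogue of our surjectivity statement, for certain affine Springer fibers of type $A$, is due to Oblomkov--Yun \cite{OY}.

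\subsection{Some features of the method}
We use geometric Satake and the dimension formula for $X_\mu(b)$. We do not use \eqref{eq:CZ}, the fundamental lemma, or the classification of root systems, so we obtain in particular a new and uniform proof of \eqref{eq:CZ}. Part of the argument does not involve the dual group, and it yields surjectivity in complete generality.

\begin{thmC}[Theorem \ref{thm:all}]
Let $G$ be any connected reductive group over $F$, let $\cP$ be a $\sigma$-stable standard parahoric subgroup, and let $b$ be basic. For every element $w$ of the Iwahori--Weyl group, every $J$-invariant class on $X_{\cP,\le w}(b)$ with coefficients in the pull-back of $\IC_w$ comes from $H^*_{\cP}(\Gr_{\cP},\IC_w)$.
\end{thmC}

\subsection{Overview of the proof}
Let $b$ be basic. We first determine the kernel of $\res$. A class that survives on $X_{\le\mu}(b)$ gives rise to an operator with non-zero trace, and this operator is nilpotent if the weight of the class is not $\le\lambda_b$. Next, the partial Frobenius shows that the kernel is a sum of weight spaces, indexed by an upward closed set that is independent of $\mu$. The idea of combining the partial Frobenius with creation and annihilation operators is taken from \cite{XZ}, where it is modeled on work of V.~Lafforgue. Finally an ample class shows that $\lambda_b$ is not in this set.

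It remains to bound the invariant cohomology from above. We pass to a variety of periodic galleries, stratified by walks in the apartment, and show that only the \emph{small} walks contribute. This notion extends Nie's small cocharacters \cite{Nie,Shi}. A walk gives a fixed point of a composite of foldings of the apartment, and since foldings do not increase distances, the small walks can be counted. Fixed points of such maps were used in the same spirit by McCammond--Thomas--Williams \cite{MTW} for rational parking functions.

\begin{rem}
For non-basic $b$ we do not determine the invariants in the cohomology of $X_{\le\mu}(b)$ itself below the top degree. We expect Theorem A to hold for them with $\lambda_b$ formed from the anti-dominant Newton point, but we have no proof. We also do not claim that the isomorphism of Theorem A takes the Mirkovi\'c--Vilonen basis to the basis given by the components.
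\end{rem}

\subsection{Organization of the paper}
The map $\res$ is defined in \S\ref{s:prelim}. In \S\ref{s:action} we bound the invariant cohomology by the number of small walks. The kernel of $\res$ is studied in \S\ref{s:trace} and \S\ref{s:pfr}. In \S\ref{s:main} we deduce Theorems A and B from a key estimate, which is proved in \S\ref{s:key}. Theorem C is proved in Appendix \ref{app}.

\subsection{Notations and conventions}
All spaces are over $\overline{\mathbb F}_q$ and are replaced by their perfections. For affine flag varieties in mixed characteristic see \cite{Zhu,BhS}. Sheaves are $\Ql$-complexes with $\ell\nmid q$, functors are derived, $\mathbb D$ is Verdier duality, and Tate twists are ignored. The cohomology of an ind-scheme is the degreewise inverse limit of the cohomology of its bounded closed subschemes.

\section{Notations and preliminaries}\label{s:prelim}
\subsection{Basic notations}\label{ss:basic}
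Fix a $\sigma$-stable standard Iwahori subgroup $I\subset K$, with pro-unipotent radical $I^+$, and put $\Fl=G(L)/I$. Let $W=X_*(T)\rtimes W_0=W_a\rtimes\Omega$ be the Iwahori--Weyl group. Let $\mathbb S_0\subset\mathbb S$ be the simple reflections of $W_0\subset W_a$. A subset $P\subset\mathbb S$ with $W_P$ finite defines a parahoric subgroup $\cP$. We identify the apartment with $X_*(T_{\mathrm{ad}})\otimes\mathbb R$ so that $t^\lambda$ acts by translation by $\lambda$, and we give it a Euclidean metric invariant under $W$ and $\sigma$.

Write $\lambda^\diamond$ for the $\sigma$-average of $\lambda$, and $\kappa(b)\in\pi_1(G)_\sigma$ for the Kottwitz invariant. The element $\lambda_b\in X_*(T)_\sigma$ is characterized by
\begin{equation}\label{eq:lb}
\lambda\le\lambda_b\iff\lambda\text{ maps to }\kappa(b)\text{ and }\lambda^\diamond\le\nu_b,
\end{equation}
see \cite[Lemma 2.1]{HV}. It is called $\tilde\lambda_b$ in \cite{ZZ}. Passing to the free quotient of $X_*(T)_\sigma$, as is done there, does not change $V_\mu(\lambda_b)_{\rel}$. The defect of $b$ is $\langle\nu_b-\lambda_b,2\rho\rangle$ by \cite{Kot,Ham}, so the dimension formula of \cite{Ham,Zhu} reads
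\begin{equation}\label{eq:dim}
\dim X_\mu(b)=\langle\mu+\lambda_b-2\nu_b,\rho\rangle .
\end{equation}

Put $\varphi(g)=b\sigma(g)b^{-1}$, so that $J=G(L)^\varphi$. Let $\Phi=b\sigma$, an automorphism of the perfect ind-scheme $\Gr$, and let $\Gamma(x)=(x,\Phi x)$ be its graph. All our constructions depend only on $[b]$ up to isomorphism. When $[b]\in B(G,\mu)$ is basic, we take $b$ to be a lift of the element $\tau\in\Omega$ with $t^\mu\in W_a\tau$. Then $\varphi$ is the Frobenius of the inner form $J_b$. It preserves $I$, so it acts on $\Fl$ and $W$, and it acts on the apartment by $\tau\sigma$. On $\Fl$ the symbols $\Phi$ and $\Gamma$ will mean $\varphi$ and its graph.

\subsection{Geometric Satake}
Let $V\mapsto\cS_V$ be the Satake equivalence, $R_K=H^*_K(\mathrm{pt})$, and $S_\lambda$ the semi-infinite orbit through $t^\lambda$ attached to $B$. We use the following facts from \cite{MV}, \cite[\S5]{ZhuI} and \cite[\S2]{Zhu}.
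\begin{itemize}
\item[(S1)] We have $H^*(\Gr,\cS_V)=V$ and $\cS_{V\otimes V'}=\cS_V*\cS_{V'}$. The monoidal structure of $H^*$ is induced by the cup product in equivariant cohomology.
\item[(S2)] The intersection complex of an $I$-orbit closure has stalks in a single parity. Hence, for closed $K$-stable $Z\subset\Gr$, the $R_K$-module $H^*_K(Z,\cS_V)$ is free, and its quotient by $R_K^{>0}$ is $H^*(Z,\cS_V)$.
\item[(S3)] We have $H^*_c(S_\lambda,\cS_V)=V(\lambda)$, placed in degree $\langle\lambda,2\rho\rangle$. The subspace $V(\lambda)\subset H^*(\Gr,\cS_V)$ restricts to zero on $\overline{S_\eta}$ unless $\lambda\le\eta$. For dominant $\eta$ we have $\Gr_{\le\eta}\subset\overline{S_\eta}$.
\end{itemize}

\subsection{Tautological classes}\label{ss:taut}
Let $\inv:\Gr\times\Gr\to[K\backslash\Gr]$ be the relative position $(g,h)\mapsto g^{-1}h$. Put $\cK_V=\inv^*\cS_V$ and $\cF_V=\Gamma^*\cK_V$. Then $\cF_\mu=\cF_{V_\mu}$ is supported on $X_{\le\mu}(b)$.

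\begin{lem}\label{lem:taut}
The pull-back $H^*_K(\Gr,\cS_V)\to H^*(\Gr\times\Gr,\cK_V)$ factors through a map $v\mapsto\tilde v$ on $V$. If $v$ restricts to zero on $\Gr_{\le\eta}$, then $\tilde v$ restricts to zero on $\inv^{-1}(\Gr_{\le\eta})$.
\end{lem}
\begin{proof}
By (S2) it suffices to show that every $r\in R_K^{>0}$, viewed as a characteristic class of the $K$-torsor $G(L)\to\Gr$, vanishes on each Schubert variety $Y$. The $T$-equivariant characteristic class restricts to $r\in H^*_T(\mathrm{pt})$ at every fixed point $t^\lambda$. Since $H_T^*(Y)$ embeds in $H^*_T(Y^T)$, this class is the constant $r$, whose image in $H^*(Y)$ is zero.
\end{proof}

The class $\tilde v$ is invariant under the diagonal action of $G(L)$. Therefore
\[
\res(v):=\Gamma^*\tilde v\in H^*(\Gr,\cF_V)^J .
\]
This is functorial in $V$. By (S1), with $p_{ij}$ the projections from $\Gr^3$,
\begin{equation}\label{eq:mult}
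\cK_{V\otimes V'}=p_{13!}(p_{12}^*\cK_V\otimes p_{23}^*\cK_{V'}),\qquad \widetilde{v\otimes v'}=p_{12}^*\tilde v\cup p_{23}^*\tilde v' .
\end{equation}

Let $c$ be the first Chern class of the ample determinant line bundle on $\Gr$ attached to a closed embedding $G\to\mathrm{GL}_n$ over $\mathcal O_F$ (see \cite{BhS}). It is $G(L)$-invariant and satisfies $\sigma^*c=qc$ and $\inv^*c=p_2^*c-p_1^*c$. By \eqref{eq:mult}, cup product with $c$ is a derivation of the fiber functor, that is, an element $e\in\widehat{\mathfrak g}$. It has degree $2$, so it is a sum of vectors in the simple root spaces. None of these is zero, by the hard Lefschetz theorem for the adjoint representation. Thus $e$ is Ginzburg's principal nilpotent element \cite{Gin}, and
\begin{equation}\label{eq:e}
\res(ev)=(q-1)\,c\cup\res(v).
\end{equation}

\subsection{The top degree}
Put $d=\dim X_\mu(b)$ and $i_0=2d-\langle\mu,2\rho\rangle=\langle\lambda_b-2\nu_b,2\rho\rangle$.

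\begin{lem}\label{lem:top}
For bounded locally closed $Z\subset\Gr$ we have $H_c^{i_0}(Z,\cF_\mu)=H_c^{2d}(Z\cap X_\mu(b))$. Moreover $\dim H^{i_0}(\Gr,\cF_\mu)^J=|J\backslash\Sigma^{\topp}|$, and $\res$ is non-zero in degree $i_0$.
\end{lem}
\begin{proof}
For $\mu'<\mu$ the stalks of $\cF_\mu$ on $X_{\mu'}(b)$ lie in degrees $\le-\langle\mu',2\rho\rangle-2$. By \eqref{eq:dim}, $H^i_c(Z\cap X_{\mu'}(b),\cF_\mu)=0$ for $i>i_0-2$. This gives the first claim. Hence $H^{i_0}(\Gr,\cF_\mu)$ is the product of the lines $H^{2d}(\overline Z)$ over $Z\in\Sigma^{\topp}$. Each $\overline Z$ is projective, so its line is spanned by the invariant class $c^d$. This gives the second claim. Finally let $v_0\in V_\mu$ be the class of the natural map from the shifted constant sheaf on $\Gr_{\le\mu}$ to $\IC_\mu$. By \eqref{eq:e}, $\res(e^dv_0)$ has component $(q-1)^dc^d\ne0$ in each line.
\end{proof}

\section{The action of $J_b(F)$}\label{s:action}
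In \S\S\ref{s:action}--\ref{s:trace} the element $b$ is basic and is chosen as in \S\ref{ss:basic}. The group $J^+=(I^+)^\varphi$ acts on each bounded $I$-stable set through a finite quotient.

\subsection{Iwahori orbits}
\begin{lem}\label{lem:lang}
Let $C$ be an $I$-orbit in $\Gr$ or $\Fl$, and let $\cG$ be an $I$-equivariant complex on $C\times\Phi C$. Then $\Gamma^*$ is an isomorphism $\Hom^*(\cG,\Ql)\to\Hom^*(\Gamma^*\cG,\Ql)^{J^+}$. Dually,
\[
H^*_c(C,\Gamma^*\cG)^{J^+}\cong H_c^{*+2\dim C}(C\times\Phi C,\cG).
\]
\end{lem}
\begin{proof}
Let $U$ be the quotient of $I^+$ by a deep $\varphi$-stable congruence subgroup. It acts transitively on $C$ and $\Phi C$ with connected stabilizers, and $J^+$ maps onto $U^\varphi$. The map $a:U\times C\to C\times\Phi C$ given by $a(g,x)=(gx,g\Phi x)$ is the composite of
\[
(g,x)\mapsto(g\varphi(g)^{-1},gx)\qquad\text{and}\qquad(h,x)\mapsto(x,h\Phi x).
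\]
The first is a $U^\varphi$-torsor by Lang's theorem, and the second is a fibration in affine spaces. So $\Hom^*(\cG,\Ql)=\Hom^*(a^*\cG,\Ql)^{U^\varphi}$. By equivariance $a^*\cG=\Ql\boxtimes\Gamma^*\cG$, and $U$ is an affine space.
\end{proof}

\subsection{Periodic galleries}\label{ss:gal}
Fix $n\ge1$ and subsets $P_1,\dots,P_n\subset\mathbb S$ with all $W_{P_i}$ finite. A \emph{gallery} is a tuple $(x_0,\dots,x_n)\in\Fl^{n+1}$ such that $x_{i-1}$ and $x_i$ have the same image in $G(L)/\cP_i$ for each $i$. Let $\widetilde X$ be the space of galleries with $x_n=\varphi(x_0)$.

\begin{defn}
A \emph{walk} is a sequence $\gamma=(w_0,\dots,w_n)$ in $W_a$ with $w_{i-1}^{-1}w_i\in W_{P_i}$ and $w_n=\varphi(w_0)$. We extend it to $i\in\Z$ by $w_{i+n}=\varphi(w_i)$ and $P_{i+n}=\varphi(P_i)$, and put $\cW_\gamma=\bigcup_{i\in\Z}w_iW_{P_i}$. The walk is \emph{small} if no $s\in\mathbb S$ satisfies $sw<w$ for all $w\in\cW_\gamma$.
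\end{defn}

\begin{prop}\label{prop:small}
The dimension of $H^*(\widetilde X)^J$ is at most the number of small walks.
\end{prop}
\begin{proof}
A point of $\widetilde X$ lies over a connected component of $\Fl$ indexed by an element of $\Omega^\varphi$. By Lang's theorem for $I$, every such element lifts to $J$. So an invariant class is determined by its restriction to the part of $\widetilde X$ over the neutral component. This part is the disjoint union, over all walks $\gamma$, of the strata $\widetilde X_\gamma$ defined by $x_i\in Iw_iI/I$. Order the walks by $\sum_{i=0}^n\ell(w_i)$, breaking ties arbitrarily. Then the unions $\widetilde X_{<\gamma}$ and $\widetilde X_{\le\gamma}$ are closed and bounded.

An $I$-orbit meets a fiber of $\Fl\to G(L)/\cP_i$ in a Schubert cell or not at all. So the space of all galleries with $x_i\in Iw_iI/I$ is an iterated fibration in affine spaces. Apply Lemma \ref{lem:lang} to the $!$-push-forward of its constant sheaf under $(x_0,x_n)$. We find that $H^*_c(\widetilde X_\gamma)^{J^+}$ is a line. This line is in degree $2\delta$ with $\delta=\dim\widetilde X_\gamma$, because a quotient of $\widetilde X_\gamma$ by a finite group has non-zero $H_c^{2\delta}$.

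Let $\xi$ be a $J$-invariant class that vanishes on $\widetilde X_{<\gamma}$. Its restriction to $\widetilde X_{\le\gamma}$ is the image of an element $\eta$ of this line. It suffices to show that $\eta=0$ when $\gamma$ is not small.

In that case let $D$ be the set of common left descents of $\cW_\gamma$. It is non-empty and $\varphi$-stable, and $W_D$ is finite. Let $w_D$ be the longest element of $W_D$ and $\mathcal D$ the parahoric subgroup of $D$. Every element of $w_D\cW_\gamma$ is minimal in its coset in $W_D\backslash W_a$. In particular $w_D\gamma$ is a walk that precedes $\gamma$.

Each $x\in\Fl$ can be written as $gwI$ with $g\in\mathcal D$ and $w$ minimal in $W_Dw$. The coset $\mathrm{pr}(x)=gI$ is well defined, and $\mathrm{pr}$ commutes with $\varphi$. For $(x_i)\in\widetilde X_\gamma$, write $x_i=gw_Dw_iI$. Then $g^{-1}x_{i-1}$ lies in $Iw_Dw_iW_{P_i}I/I$, so $\mathrm{pr}(x_{i-1})=\mathrm{pr}(x_i)$. Hence $\mathrm{pr}(x_0)$ is fixed by $\varphi$, and it equals $jI$ for some $j\in\mathcal D^\varphi$. Then $(j^{-1}x_i)\in\widetilde X_{w_D\gamma}$.

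Thus $\widetilde X_\gamma$ is covered by finitely many $J$-translates of $\widetilde X_{<\gamma}$. By invariance, $\xi$ vanishes on the closure of every irreducible component $Z$ of $\widetilde X_\gamma$. Since $H^{2\delta}_c(\widetilde X_\gamma)$ embeds in $\bigoplus_ZH^{2\delta}(\overline Z)$, we get $\eta=0$.
\end{proof}

\subsection{Comparison with Satake sheaves}\label{ss:BS}
Take $P_1=\mathbb S_0$, and let $P_2,\dots,P_n$ be the singletons given by a reduced word for $t^\mu\tau^{-1}$. The $K$-equivariant map
\[
m:\BS=\cP_1\times^I\cdots\times^I\cP_n/I\longrightarrow\Gr,\qquad(g_i)\longmapsto g_1\cdots g_nbK,
\]
has image $\Gr_{\le\mu}$. The decomposition theorem gives an equivariant isomorphism $m_*\Ql\cong\bigoplus_j\cS_{V_j}[n_j]$ with irreducible $V_j$, one of which is $V_\mu$. Put $V_{\BS}=\bigoplus_jV_j$.

\begin{lem}\label{lem:BS}
\begin{enumerate}
\item As ungraded representations of $J$, we have $H^*(\widetilde X)\cong H^*(\Gr,\cF_{V_{\BS}})$.
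\item The dimension of $V_{\BS}(\lambda)$ is the number of $(v_i)\in\prod_iW_{P_i}$ with $v_1\cdots v_n\tau\in t^\lambda W_0$.
\item The groups $H_c^*(C_1\times C_2,\cK_{V_\mu})$, for all $I$-orbits $C_1,C_2\subset\Gr$, lie in one and the same parity.
\end{enumerate}
\end{lem}
\begin{proof}
The base change of $m$ along $\inv$ is the map $(x_1,\dots,x_n)\mapsto(x_1K,x_nbK)$ on galleries of type $(P_2,\dots,P_n)$. Its value lies on the graph of $\Phi$ exactly when $x_0:=\varphi^{-1}(x_n)$ and $x_1$ have the same image in $\Gr$. This gives (1) by proper base change. The preimage of $C_1\times C_2$ is stratified by iterated fibrations in affine spaces, obtained by fixing the $I$-orbit of each $x_i$. This gives (3).

By (S3), $H_c^*(m^{-1}S_\lambda)=\bigoplus_jV_j(\lambda)[n_j]$ is a graded summand of $H^*(\BS)$, so it is even. Its dimension is therefore the Euler characteristic of $m^{-1}S_\lambda$, which is the number of $T$-fixed points. This gives (2).
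\end{proof}

\section{Traces of correspondences}\label{s:trace}
\subsection{Trace functionals}\label{ss:trace}
Let $\cK$ be a complex on $\Gr\times\Gr$ or $\Fl\times\Fl$, and let $\cB$ be a constructible complex on the first factor with bounded support $Y$. Consider
\[
\theta\in\Hom^*(\cK,\mathbb D\cB\boxtimes\Phi_*\cB)=\Hom^*(p_{2!}(p_1^*\cB\otimes\cK),\Phi_*\cB).
\]
By the K\"unneth formula, $\theta$ sends a class $a\in H^*(\cK)$ to a linear map $\theta(a):H^*(\cB)\to H^*(\Phi_*\cB)$. In the second description of $\theta$, this map is $\beta\mapsto\theta(p_1^*\beta\cup a)$. Pulling $\theta$ back along $\Gamma$ gives a functional
\[
t_\theta:H^*(Y,\Gamma^*\cK)\to H^*(Y,\mathbb D\cB\otimes\cB)\to H^*(Y,\mathbb D\Ql)\to\Ql .
\]
On an external product $\beta^\vee\boxtimes\beta'$, pull-back along $\Gamma$ followed by the last two arrows gives $\langle\beta^\vee,\Phi^*\beta'\rangle$. Therefore, with $\operatorname{tr}$ the alternating trace,
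\begin{equation}\label{eq:trace}
t_\theta(\Gamma^*a)=\operatorname{tr}\bigl(\Phi^*\circ\theta(a)\mid H^*(\cB)\bigr).
\end{equation}

\subsection{Vanishing of tautological classes}
\begin{prop}\label{prop:vanish}
Let $\lambda\in X_*(T)$ and $v\in V_\mu(\lambda)$. If $\res(v)\ne0$, then $\lambda^\diamond\le\nu_b$.
\end{prop}
\begin{proof}
Write $\cK=\cK_{V_\mu}$. Choose a minimal bounded closed $I$-stable set on which $\res(v)$ is non-zero, and an open $I$-orbit $C$ in it. On this set, and hence on $Y=\overline C$, the class $\res(v)$ is the image of a non-zero $\eta\in H_c^*(C,\cF_\mu)^{J^+}$.

Let $\cB$ be the intersection complex of $Y$, and put $\cG=\mathbb D\cB\boxtimes\Phi_*\cB$. It is a shifted constant sheaf on $C\times\Phi C$. By Lemma \ref{lem:lang} there is a morphism $\theta$ from $\cK$ to a shift of $\cG$, defined over $C\times\Phi C$, such that $\Gamma^*\theta$ pairs non-trivially with $\eta$.

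We claim that $\theta$ extends to $Y\times\Phi Y$. Let $j$ be the inclusion of a product of two $I$-orbits. By (S2), $j^!\cG$ has constant cohomology sheaves in even degrees. By Lemma \ref{lem:BS}(3), all the groups $\Hom^*(j^*\cK,j^!\cG)$ lie in the same parity. So the long exact sequences attached to this stratification break into short ones, which proves the claim. Now $t_\theta(\res v)\neq0$. By \eqref{eq:trace}, the operator $\Phi^*\circ\theta(\tilde v)$ is not nilpotent.

Transport $(\cB,V_\mu,v,\theta)$ by the automorphism $\Phi^k$. We obtain $\cB_k=\Phi^k_*\cB$, a vector $v_k\in V_{\sigma^k\mu}(\sigma^k\lambda)$, and maps $\theta_k(\tilde v_k):H^*(\cB_k)\to H^*(\cB_{k+1})$. Non-nilpotence means that for all $r\ge1$,
\[
\theta_{r-1}(\tilde v_{r-1})\circ\cdots\circ\theta_0(\tilde v_0)\ne0 .
\]
Put $u=v_0\otimes\cdots\otimes v_{r-1}$, a vector in the tensor product $V$ of the $V_{\sigma^k\mu}$. By \eqref{eq:mult} the composite above is, up to sign, $\Theta(\tilde u)$, where $\Theta\in\Hom^*(\cK_V,\mathbb D\cB_0\boxtimes\cB_r)$ is the composite of the $\theta_k$. So $\tilde u$ is non-zero on $Y\times\Phi^rY$.

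For sufficiently divisible $r$, the vector $u$ has weight $r\lambda^\diamond$, and $\Phi^rY=t^{r\nu_b}Y$ with $r\nu_b$ central. Choose a dominant $\zeta$ with $\inv(Y\times Y)\subset\Gr_{\le\zeta}$. By Lemma \ref{lem:taut}, $u$ is non-zero on $\Gr_{\le\zeta+r\nu_b}$. So $r\lambda^\diamond\le\zeta+r\nu_b$ by (S3). Divide by $r$ and let $r\to\infty$.
\end{proof}

\section{The partial Frobenius}\label{s:pfr}
Let $\kk(V)\subset V$ be the kernel of $\res$. It is additive in $V$ and is preserved by $\widehat G$-equivariant maps.

\subsection{Frobenius on the dual group}
Define $V^\sigma$ by $\cS_{V^\sigma}=\sigma^*\cS_V$, and let $f_V:V\to V^\sigma$ be the pull-back $\sigma^*$ on cohomology. This is a monoidal isomorphism of fiber functors. So there is an automorphism $\vartheta$ of $\widehat G$ with $gf_V=f_V\vartheta(g)$ for all $g$ and $V$.

\begin{lem}\label{lem:orbit}
The fixed group $H=\widehat G^\vartheta$ is the subgroup of $\widehat T$ with character group $X_*(T)_\sigma$. If $\widehat G\to\mathrm{SL}(E)$ is a closed embedding, then $f_E\in\Hom(E,E^\sigma)$ has closed $\widehat G$-orbit and stabilizer $H$.
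\end{lem}
\begin{proof}
The map $f_V$ sends $V(\lambda)$ to $V^\sigma(\sigma^{-1}\lambda)$, and $f_Ve=qef_V$. So $\vartheta$ preserves $\widehat T$, its fixed group there has characters $X_*(T)_\sigma$, and $\vartheta(e)=q^{-1}e$. Hence $\vartheta=\mathrm{Ad}(s)\vartheta_0$, where $s=2\rho(q^{-1/2})$ and $\vartheta_0$ preserves the pinning given by $\widehat T$ and $e$. The automorphism $\vartheta_0$ has finite order and fixes $s$. So $H$ centralizes a positive power of $s$, and $H\subset\widehat T$.

We have $g\cdot f_E=f_E\vartheta(g)g^{-1}$. The set of all $\vartheta(g)g^{-1}$ is a translate of the $\widehat G$-conjugacy class of the semisimple element $(s\vartheta_0)^{-1}$ of $\widehat G\rtimes\langle\vartheta_0\rangle$. This class is closed by \cite[Theorem 9.2]{Bor}.
\end{proof}

\subsection{The kernel is a sum of weight spaces}
\begin{prop}\label{prop:weights}
There is an upward closed subset $A\subset X_*(T)_\sigma$, depending only on $[b]$, such that $\kk(V)=\bigoplus_{\lambda\in A}V(\lambda)_{\rel}$ for all $V$.
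\end{prop}
\begin{proof}
Let $V'$ and $E$ be representations, each of a single parity. By \eqref{eq:mult}, $\res(v'\otimes y)$ is the class $\tilde v'(x_0,x_1)\cup\tilde y(x_1,\Phi x_0)$ on $\Gr^2$. Pull it back by the partial Frobenius $(z_0,z_1)\mapsto(z_1,\Phi z_0)$, which is an automorphism of $\Gr^2$. Since $(\Phi\times\Phi)^*\tilde y$ is the class attached to $f_E(y)$, the result is $\pm\res(f_E(y)\otimes v')$, with a sign depending only on the parities. So $v'\otimes y\mapsto f_E(y)\otimes v'$ maps $\kk(V'\otimes E)$ into $\kk(E^\sigma\otimes V')$.

Apply this with $V'=V\otimes E^*$ to the image of $v\in\kk(V)$ under the coevaluation $V\to V\otimes E^*\otimes E$, and permute the factors. With $U=\Hom(E,E^\sigma)$ we get
\[
v\in\kk(V)\implies v\otimes f_E\in\kk(V\otimes U).
\]
By additivity this holds for all $V$ and $E$. By iteration, $v\otimes f_E^{\otimes k}\in\kk(V\otimes U^{\otimes k})$.

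Choose $E$ as in Lemma \ref{lem:orbit}, and let $a:V\to V''$ be an $H$-equivariant linear map between representations of $\widehat G$. The orbit of $f_E$ is closed and $\widehat G$ is reductive. So there is a $\widehat G$-equivariant polynomial map $U\to\Hom(V,V'')$ with value $a$ at $f_E$. Its homogeneous parts give $\widehat G$-equivariant maps $a_k:V\otimes U^{\otimes k}\to V''$ with $a(v)=\sum_ka_k(v\otimes f_E^{\otimes k})$. Hence $a(\kk(V))\subset\kk(V'')$. The isotypic components for $H$ are the spaces $V(\lambda)_{\rel}$, so $\kk(V)$ has the stated form for a set $A$ independent of $V$.

Let $\lambda\in A$, and let $\alpha$ be the image in $X_*(T)_\sigma$ of a simple coroot. Let $e_\alpha\neq0$ be the component of $e$ of $H$-weight $\alpha$. Choose a non-zero $v\in V(\lambda)_{\rel}$ for some $V$, and $h\in\operatorname{Lie}\widehat T$ with $[e_\alpha,h]\ne0$. Then $v\otimes h\in\kk(V\otimes\widehat{\mathfrak g})$. By \eqref{eq:e} the same holds for $e(v\otimes h)$. Its component of weight $\lambda+\alpha$ is $e_\alpha v\otimes h+v\otimes[e_\alpha,h]\neq0$. So $\lambda+\alpha\in A$.
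\end{proof}

\section{The main result}\label{s:main}
\subsection{The basic case}
The following proposition is proved in \S\ref{s:key}.

\begin{prop}[Key estimate]\label{prop:key}
In the setting of \S\ref{ss:gal}, assume $P_1=\mathbb S_0$. Then the number of small walks is at most the number of $(v_i)\in\prod_iW_{P_i}$ such that $v_1\cdots v_n\tau\in t^\lambda W_0$ with $\lambda^\diamond\le\nu_b$.
\end{prop}

\begin{thm}\label{thm:basic}
Let $b$ be basic. For every representation $V$ of $\widehat G$, the map $\res:V\to H^*(\Gr,\cF_V)^J$ is surjective with kernel $\bigoplus_{\lambda\not\le\lambda_b}V(\lambda)_{\rel}$.
\end{thm}
\begin{proof}
If $\mu$ does not map to $\kappa(b)$, then $\cF_\mu=0$ and $V_\mu$ has no weight $\le\lambda_b$. Otherwise $[b]\in B(G,\mu)$. So by Proposition \ref{prop:vanish} and \eqref{eq:lb}, every $\lambda\notin A$ satisfies $\lambda\le\lambda_b$. By Lemma \ref{lem:top} some $\lambda\notin A$ has $\langle\lambda,2\rho\rangle=\langle\lambda_b,2\rho\rangle$, and this $\lambda$ must be $\lambda_b$. Since $A$ is upward closed, its complement is exactly $\{\lambda\le\lambda_b\}$. This determines the kernel for all $V$.

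Now let $[b]\in B(G,\mu)$, and take $V=V_{\BS}$ as in \S\ref{ss:BS}. Lemma \ref{lem:BS} and Propositions \ref{prop:small} and \ref{prop:key} give
\[
\dim H^*(\Gr,\cF_V)^J\le\#\{\text{small walks}\}\le\sum_{\lambda\le\lambda_b}\dim V(\lambda)_{\rel}=\dim\res(V).
\]
So $\res$ is surjective for $V_{\BS}$, and hence for its direct summand $V_\mu$.
\end{proof}

\subsection{The general case}
Let $Q=MN$, $\iota$ and $\pi$ be as in the introduction. The argument below is a sheaf-theoretic form of the reduction to a Levi subgroup in \cite{GHKR}.

\begin{thm}\label{thm:general}
Theorem B holds.
\end{thm}
\begin{proof}
Put $h=\langle\nu_b,2\rho\rangle$ and $\cG=\pi_!\iota^*\IC_\mu$. The weight functors of $M$ take $\cG$ to $H_c^*(S_\lambda,\IC_\mu)$, and they are exact and jointly faithful on the Satake category of $M$. So by (S3), on the components of $\Gr_M$ lying over $\kappa_M(b)$ we have $\cG=\cS^M_{V'}[-h]$. Here $V'$ is a representation of $\widehat M$ whose weight spaces are the $V_\mu(\lambda)$ with $\lambda$ over $\kappa_M(b)$. We claim that there is a $J$-equivariant isomorphism
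\begin{equation}\label{eq:levi}
\pi_!\iota^*\cF_\mu\cong\Gamma^*\inv^*\cG[2h]=\cF^M_{V'}[h],
\end{equation}
where $\Gamma$ and $\inv$ now refer to $M$.

The automorphism $\varphi$ of $N(L)$ is topologically nilpotent. So $\mathscr L(u)=u^{-1}\varphi(u)$ is a bijection of $N(L)$, and of every bounded open subgroup that $\varphi$ maps into itself. Let $Y\subset\Gr_M$ be bounded and closed, and write $N_y$ for the stabilizer of $y$ in $N(L)$. The Moy--Prasad filtrations provide two such subgroups $N'\lhd N''$ with the following properties for all $y\in Y$. Both $N_y$ and $N_{\Phi y}$ lie between $N'$ and $N''$, and $u\in N''$ whenever $(y,u\Phi y)$ is in the support of $\cK_{V_\mu}$. Since $\varphi$ is nilpotent on $U=N''/N'$, the map $\mathscr L$ is an automorphism of the variety $U$.

On $Y\times U$ define $\alpha(y,u)=uy$ and $\beta(y,u)=(y,u\Phi y)$. As $\Phi(uy)=\varphi(u)\Phi y$, we have
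\[
\alpha^*\cF_\mu=(\mathrm{id}\times\mathscr L)^*\beta^*\cK_{V_\mu}.
\]
The maps $\alpha$ and $\beta$ are fibrations onto closed subsets of $\Gr_Q$ and $Y\times\Gr_Q$. These subsets contain all points $uy$ and $(y,u\Phi y)$, with $u\in N(L)$, in the respective supports. The fibers are the affine spaces $N_y/N'$ and $N_{\Phi y}/N'$. Since $N_{\Phi y}=\varphi(N_y)$, the first dimension exceeds the second by $\dim N'/\varphi(N')=h$.

Taking the $!$-push-forward to $Y$ gives \eqref{eq:levi} over $Y$, up to the rank one local system that compares the top cohomology of the two fibers. This local system is the pull-back under $\inv\circ\Gamma$ of an $M(\mathcal O_L)$-equivariant local system on $\Gr_M$. The latter is trivial, because Schubert varieties are simply connected and $M(\mathcal O_L)$ is connected. The construction is compatible with enlarging $N''$ and shrinking $N'$. So it is compatible with enlarging $Y$ and with the action of $J$. This proves the claim.

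Theorem \ref{thm:basic} for $M$ now gives the formula in Theorem B, since $\lambda_b$ is the same for $M$ and for $G$, and $\langle\lambda,2\rho\rangle=\langle\lambda,2\rho_M\rangle+h$ for the weights of $V'$. Finally, each $Z\in\Sigma^{\topp}$ has a dense open subset in exactly one piece of $\Gr_Q$. So by Lemma \ref{lem:top} and its proof, the invariants in degree $i_0$ have dimension $|J\backslash\Sigma^{\topp}|$.
\end{proof}

\section{Proof of the key estimate}\label{s:key}
\subsection{Foldings}
We keep the setting of \S\ref{ss:gal}. Let $o$ be the barycenter of the base alcove, which is fixed by $\varphi$. The walls of the finite group $W_{P_i}$ cut the apartment into chambers. For such a chamber $C_i$, let $f_{C_i}$ be the \emph{folding} that sends a point to the unique point of its $W_{P_i}$-orbit in $\overline{C_i}$. It does not increase distances, and it strictly decreases the distance between two points in different open chambers.

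For a walk $\gamma$ put $p_i=w_i^{-1}o$. Its \emph{pattern} is $(C_1,\dots,C_n)$, where $C_i$ is the chamber of $W_{P_i}$ containing $p_{i-1}$. Then $p_{i-1}=f_{C_i}(p_i)$ and $p_n=\varphi(p_0)$. So $p_0$ is a fixed point of
\[
\Psi=f_{C_1}\circ\cdots\circ f_{C_n}\circ\varphi .
\]

\begin{lem}\label{lem:inj}
Two small walks with the same pattern are equal.
\end{lem}
\begin{proof}
Call them $\gamma=(w_i)$ and $\gamma'=(w_i')$. The distance from $p_i$ to $p_i'$ is non-decreasing and periodic in $i$, hence constant. So $p_i$ and $p_i'$ lie in the same chamber of $W_{P_i}$, and $w_{i-1}^{-1}w_i=w_{i-1}'^{-1}w_i'$ for all $i\in\Z$. Thus $w_i'=jw_i$ for a fixed $j\in W_a$.

Identify elements of $W_a$ with alcoves, and suppose that a wall $\mathfrak h$ separates two elements of $\cW_\gamma$. Consecutive cosets $w_iW_{P_i}$ overlap, so $\mathfrak h$ separates two elements of one such coset. Then $w_i^{-1}\mathfrak h$ is a wall of $W_{P_i}$, and it does not separate $p_i$ from $p_i'=w_i^{-1}j^{-1}o$. Therefore $\cW_\gamma$ lies on one side of each wall that separates $o$ from $j^{-1}o$.

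Every non-empty $\cW\subset W_a$ has a meet $\bigwedge\cW$ in the right weak order \cite[Theorem 3.2.1]{BB}, and $\gamma$ is small exactly when $\bigwedge\cW_\gamma=1$. For $s\in\mathbb S$, left multiplication by $s$ is an order isomorphism from $\{w\mid sw>w\}$ onto $\{w\mid sw<w\}$, and both sets are closed under meets. So $\bigwedge s\cW=s\bigwedge\cW$ whenever $\cW$ lies on one side of the wall of $s$. By the previous paragraph this applies successively to the letters of a reduced word for $j$. We obtain $1=\bigwedge j\cW_\gamma=j\bigwedge\cW_\gamma=j$.
\end{proof}

\subsection{The weight of a pattern}
\begin{proof}[Proof of Proposition \ref{prop:key}]
Let $(C_1,\dots,C_n)$ be any tuple of chambers. Since $P_1=\mathbb S_0$, we have $C_1=uC^+$ with $u\in W_0$ and $C^+$ the dominant chamber. On points deep in $C_1$, each folding in $\Psi$ acts by a fixed element $v_i\in W_{P_i}$. There $\Psi=v_1\cdots v_n\tau\sigma$, and the linear part of this map preserves $C_1$. Hence for some $\lambda\in X_*(T)$,
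\[
u^{-1}v_1v_2\cdots v_n\tau\sigma(u)=t^\lambda .
\]
Attach to $(C_i)$ the tuple $(u^{-1}v_1,v_2,\dots,v_n)$. By the last equation this tuple determines $u$. It then determines $C_i$, as the chamber containing $v_i\cdots v_n\tau\sigma(p)$ for $p$ deep in $uC^+$. By Lemma \ref{lem:inj}, distinct small walks therefore give distinct tuples.

It remains to see that $\lambda^\diamond\le\nu_b$ if $\Psi$ has a fixed point. Let $p$ be a fixed point of $u^{-1}\Psi u$, and let $\eta$ be a $\sigma$-invariant regular dominant vector. For large $r$ we have $u^{-1}\Psi u(r\eta)=r\eta+\lambda$. Since $\Psi$ does not increase distances,
\[
|r\eta+\lambda-p|\le|r\eta-p| .
\]
Squaring and letting $r\to\infty$ gives $(\eta,\lambda)\le0$ for all such $\eta$. As $t^\lambda\in W_a\tau$, the vector $\lambda^\diamond-\nu_b$ lies in the span of the coroots. So $\lambda^\diamond\le\nu_b$.
\end{proof}

\appendix
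\section{Arbitrary groups and parahoric levels}\label{app}
\subsection{Basic definitions}
Let $G$ be any connected reductive group over $F$, with a $\sigma$-stable Iwahori subgroup $I$ and Iwahori--Weyl group $W=W_a\rtimes\Omega$. Let $\cP\supset I$ be a $\sigma$-stable parahoric subgroup, and $\Gr_{\cP}=G(L)/\cP$. For $w\in W$, let $\IC_w$ be the intersection complex of the closure of $\cP w\cP/\cP$. Its pull-back $\cF_w$ under $g\mapsto g^{-1}b\sigma(g)$ is supported on the closed affine Deligne--Lusztig variety $X_{\cP,\le w}(b)$.

Let $b$ be basic. If $\cF_w\ne0$, we may take $b$ to be a lift of the element $\tau\in\Omega$ with $w\in W_a\tau$. Lemma \ref{lem:lang} for $\Fl$, Proposition \ref{prop:small}, formula \eqref{eq:trace} and Lemma \ref{lem:inj} use only $I$, $W$ and $\varphi$. They hold here with the same proofs.

\subsection{Bott--Samelson sheaves}
Let $R=H_I^*(\mathrm{pt})$. For a word $\underline s=(s_1,\dots,s_n)$ in $\mathbb S$, let $\cE(\underline s)$ be the push-forward to $\Fl$ of the constant sheaf on the Bott--Samelson variety. Then
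\[
H^*_I(\cE(\underline s))=R\otimes_{R^{s_1}}R\otimes\cdots\otimes_{R^{s_n}}R,\qquad H^*(\cE(\underline s))=\Ql\otimes_RH^*_I(\cE(\underline s)).
\]
Let $\Lambda\subset R^2$ be the weight lattice of the reduced root system attached to $W_a$. Every coroot is primitive in the coroot lattice. So for each $s\in\mathbb S$ there is $\delta_s\in\Lambda$ with $\partial_s\delta_s=1$, where $\partial_s$ is the Demazure operator. Replacing $R$ by $\operatorname{Sym}\Lambda$ and $\Ql$ by $\Z$ therefore defines lattices in these groups. The map $\Phi^*:H^{2k}(\cE(\varphi\underline s))\to H^{2k}(\cE(\underline s))$ is $q^k$ times an isomorphism of lattices.

We use three kinds of equivariant morphisms, all of which preserve the lattices.
\begin{itemize}
\item \emph{Restriction} $\cE(s)\to\cE(\emptyset)$ induces $r\otimes r'\mapsto rr'$.
\item \emph{Integration} $\cE(s,s)\to\cE(s)[-2]$ over the middle point, suitably scaled, induces $r\otimes r'\otimes r''\mapsto r\partial_s(r')\otimes r''$.
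\item The \emph{braid morphism} $\cE(s,t,\dots)\to\cE(t,s,\dots)$ factors through the common constant summand and fixes $1$.
\end{itemize}
The third induces the unique bimodule map of degree $0$ that fixes $1$ (see \cite{Lib}). To see that it is integral, consider the complex reductive group with character lattice $\Lambda$ and simple roots $\alpha_s,\alpha_t$. The closure of the graph of the birational map between the two Bott--Samelson resolutions of its flag variety induces such a bimodule map on integral equivariant cohomology.

\subsection{The main result}
\begin{thm}\label{thm:all}
For basic $b$, the pull-back $H^*_{\cP}(\Gr_{\cP},\IC_w)\to H^*(\Gr_{\cP},\cF_w)^J$ is surjective.
\end{thm}
\begin{proof}
First let $\cP=I$, and write $w=s_1\cdots s_n\tau$ reduced. If $n=0$, the variety is a single $J$-orbit of points and there is nothing to prove. Otherwise form $\widetilde X$ with $P_i=\{s_i\}$. By the decomposition theorem it suffices to show that $H_I^*(\cE(\underline s))\to H^*(\widetilde X)^J$ is surjective. By Proposition \ref{prop:small} it suffices to show that its rank is at least the number of small walks.

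For a walk $\gamma$ put $A(\gamma)=\{1\le i\le n\mid w_{i-1}s_i<w_{i-1}\}$. This set encodes the pattern of $\gamma$, so it distinguishes small walks by Lemma \ref{lem:inj}. Choose reduced words $\underline w_i$ for the $w_i$, with $\underline w_n=\varphi(\underline w_0)$. Following Libedinsky's light leaves \cite{Lib}, we define morphisms $\theta_i$ from $\cE(\underline w_{i-1},s_i)$ to a shift of $\cE(\underline w_i)$.
\begin{itemize}
\item If $i\notin A(\gamma)$, apply restriction to the last letter if $w_i=w_{i-1}$, and then apply braid morphisms. This has degree $0$ and fixes $1$.
\item If $i\in A(\gamma)$, use braid morphisms to make $\underline w_{i-1}$ end in $s_i$, and integrate. Apply restriction to the last letter if $w_i\ne w_{i-1}$, and then apply braid morphisms. This has degree $-2$ and sends $(1\cdot\delta_{s_i})\otimes1$ to $1$.
\end{itemize}
Their composite is an element $\theta_\gamma\in\Hom^*(\cB*\cE(\underline s),\Phi_*\cB)$, where $\cB=\cE(\underline w_0)$. By \S\ref{ss:trace} it defines a functional $t_\gamma$ on $H^*(\widetilde X)$.

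For $A\subset\{1,\dots,n\}$ let $a_A=r_1\otimes\cdots\otimes r_n\otimes1$, where $r_i=\delta_{s_i}$ for $i\in A$ and $r_i=1$ otherwise. By \eqref{eq:trace}, the value of $t_\gamma$ on the pull-back of $a_A$ is an integer. Modulo $q$ only $H^0(\cB)$ contributes to the trace. So this integer is congruent to the degree $0$ part of $\beta_n$, where $\beta_0=1$ and $\beta_i=\theta_i(\beta_{i-1}r_i\otimes1)$. The class $\beta_i$ has degree
\[
2\,|A\cap[1,i]|-2\,|A(\gamma)\cap[1,i]| .
\]
If one of these numbers is negative, then $\beta_n=0$. If $A=A(\gamma)$, then every $\beta_i$ is $1$. So the matrix of values of the $t_\gamma$ on the classes $a_{A(\gamma')}$, for small $\gamma$ and $\gamma'$, is unitriangular modulo $q$. Its determinant is therefore non-zero, which settles the case $\cP=I$.

In general let $p:\Fl\to\Gr_{\cP}$ be the projection, and $R_{\cP}=H^*_{\cP}(\mathrm{pt})$. The complex $p^*\IC_w$ is a shifted intersection complex, with equivariant cohomology $R\otimes_{R_{\cP}}H^*_{\cP}(\IC_w)\otimes_{R_{\cP}}R$. On the graph of $b\sigma$, both copies of $R$ act through characteristic classes on $\Fl$. So by the first case, every invariant class in $H^*(\Fl,p^*\cF_w)$ is a sum of classes $r\cup p^*a$, with $r\in R$ and $a$ in the image of $H^*_{\cP}(\IC_w)$. Integration along $p$ maps $R$ onto $R_{\cP}$, and this image is an $R_{\cP}$-module. Given an invariant class $\xi$ on $\Gr_{\cP}$, choose $r_0\in R$ with integral $1$. Integrating $r_0\cup p^*\xi$ shows that $\xi$ is in the image.
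\end{proof}

\end{document}
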